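\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\CC}{\mathbf C}\newcommand{\QQ}{\mathbf Q}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}\newcommand{\PP}{\mathbf P}
\newcommand{\OK}{\mathcal O_K}\newcommand{\pp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}\newcommand{\cT}{\mathcal T}
\newcommand{\pq}{[\![q]\!]}\newcommand{\lsq}{(\!(q)\!)}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\trdeg}{trdeg}\DeclareMathOperator{\ev}{ev}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\title{A monodromy theorem for arithmetic integral curves}
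\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a nonlinear version of the theorem of André, Chudnovsky and Katz on $G$-functions. Consider a power series with integral coefficients which is meromorphic of order zero on the unit disk and satisfies an algebraic differential equation. We show that the linearization of its minimal equation has nilpotent $p$-curvature for almost all $p$, and is therefore regular singular at the origin, with rational exponents. There is no restriction on the order of the equation or on its singularities.

In particular, a vector field to which Fonseca's generalization of Nesterenko's theorem applies has rational eigenvalues at the base point. The proof constructs an overconvergent $p$-adic invariant manifold containing the integral curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A question of Fonseca}

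Set $\theta=q\frac{d}{dq}$. Nesterenko \cite{Nes} proved that, for $0<|z|<1$, at least three of the numbers $z,E_2(z),E_4(z),E_6(z)$ are algebraically independent. Fonseca \cite[Theorem 1.2]{Fon} extended this to the following situation.
\begin{enumerate}
\item[(F)] $K$ is a number field, and $\mathcal X$ is a quasi-projective arithmetic scheme over $\OK$ whose generic fiber $X$ is smooth of dimension $n\ge2$. A formal curve $\hat\varphi:\operatorname{Spf}\OK\pq\to\mathcal X$ satisfies $\theta\hat\varphi=v\circ\hat\varphi$ for a vector field $v$ on $X$, and is Zariski-dense in a quantitative sense. For each $\sigma:K\hookrightarrow\CC$ it extends to an analytic curve of moderate growth on a disk of radius $R_\sigma$, and $\prod_\sigma R_\sigma=1$.
\end{enumerate}
The conclusion is that every value of the curve away from the origin has transcendence degree at least $n-1$. The known instances of (F) all come from modular forms. Fonseca \cite[\S1.4]{Fon}, following Zudilin, asks whether there are others. One would therefore like to know what the existence of a single such curve implies about $v$.

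For linear equations there is a classical answer. By the theorem of the Chudnovskys \cite{CC}, together with work of André and Bombieri (see \cite{And}), the minimal operator of a $G$-function is globally nilpotent. By Katz's monodromy theorem \cite{Kat}, it is then Fuchsian with rational exponents. Thus one arithmetic solution constrains all the solutions. The Chudnovskys' proof uses the fact that the derivatives of the function span a space of finite dimension over $K(q)$, which fails for nonlinear equations. We prove a nonlinear analog by a different method.

\subsection{Main results}

\subsubsection{Arithmetic tuples}

A meromorphic function $g$ on the unit disk $D$ has \emph{order zero} if its Nevanlinna characteristic satisfies $T(r,g)=O((1-r)^{-\varepsilon})$ for every $\varepsilon>0$. These functions form a field which is stable under differentiation (by the lemma on the logarithmic derivative, \cite[Chapter 2]{Hay}).

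\begin{defi}
A tuple $\mathbf f=(f_1,\dots,f_s)\in\OK\pq^s$ has \emph{radius at least $R$} if there are germs $\chi_\sigma$ of biholomorphisms of $(\CC,0)$, one for each $\sigma:K\hookrightarrow\CC$, such that every $f_i^\sigma\circ\chi_\sigma$ is the germ of a meromorphic function on $D$ and
\[
\prod_\sigma|\chi_\sigma'(0)|\ge R .
\]
The tuple is \emph{arithmetic} if this holds with $R=1$ and with meromorphic functions of order zero.
\end{defi}

For example, any tuple of series $\sum a_mq^m\in\ZZ\pq$ with $\log^+|a_m|\le m^{o(1)}$ is arithmetic. So is the series $qJ(q)$, where $J$ is the modular invariant. The value $R=1$ is the borderline case left out by the algebraicity criteria of André and Bost \cite{And,Bos}.

\subsubsection{The monodromy theorem}

Suppose that $L=K(\mathbf f)\subset K\lsq$ is stable under $\theta$. Its \emph{variational module} is the differential module
\[
\cV_L=\Omega^1_{L/K}\otimes_LK\lsq,\qquad \nabla(dg)=d(\theta g)\quad(g\in L).
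\]
Its solutions are the first order deformations of $\mathbf f$ as a solution of all the algebraic differential equations that $\mathbf f$ satisfies. It can be reduced modulo almost every prime $\pp$ of $K$; see Section \ref{secmod}.

\begin{theorem}\label{main}
Let $\mathbf f$ be an arithmetic tuple such that $L=K(\mathbf f)$ is stable under $\theta$. Then $\cV_L$ has nilpotent $p$-curvature modulo all but finitely many primes $\pp$. In particular, $\cV_L$ is regular singular with rational exponents.
\end{theorem}

\begin{coro}\label{corF}
In situation \textup{(F)}, all the eigenvalues of the linear part of $v$ at $\hat\varphi(0)$ are rational numbers.
\end{coro}

The vector fields relevant to Nesterenko's method are thus completely resonant at the base point, in every dimension. For the Ramanujan equations the eigenvalues are $1,1,0,0$.

\subsubsection{Scalar equations}

Let $f\in K\pq$ satisfy $P(f,\theta f,\dots,\theta^nf)=0$, where $P\in K\lsq[Y_0,\dots,Y_n]$. The \emph{linearization} of $P$ along $f$ is the operator
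\[
\cL_P=\sum_{i=0}^n\frac{\partial P}{\partial Y_i}(f,\theta f,\dots,\theta^nf)\,\theta^i .
\]
When $\cL_P\ne0$, we denote its indicial polynomial at $0$ by $I_P$.

\begin{coro}\label{corscalar}
Let $(q,g_1,\dots,g_s,f)$ be an arithmetic tuple such that $L_0=K(q,g_1,\dots,g_s)$ is stable under $\theta$. Suppose that $f$ satisfies an equation $P=0$ with coefficients in $L_0$ and $\cL_P\neq0$. Then
\[
\trdeg_{L_0}L_0(f,\theta f,\theta^2f,\dots)\le\#\{\text{rational roots of }I_P,\text{ with multiplicity}\}.
\]
\end{coro}

Take $L_0=K(q)$. If $P$ has minimal order, the corollary says that $\cL_P$ is regular singular with rational exponents. If instead $I_P$ has no rational root, it says that $f$ is algebraic. One can also take $L_0=\QQ(q,E_2,E_4,E_6)$, and so restrict the equations by which Nesterenko's system could be extended.

Nilpotence carries more information than the exponents do. Here is one consequence.

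\begin{coro}\label{cordiv}
Let $(q,f_1,\dots,f_n)\in\ZZ\pq^{n+1}$ be arithmetic and algebraically independent, and suppose that $\theta f_i=P_i(q,f_1,\dots,f_n)$ with $P_i\in\QQ(q,X_1,\dots,X_n)$. Write
\[
\sum_{i=1}^n\frac{\partial P_i}{\partial X_i}(q,f_1,\dots,f_n)=\sum_me_mq^m .
\]
Then, for almost all primes $p$, we have $e_{mp}\equiv e_m \pmod p$ for all $m$.
\end{coro}

For the Ramanujan equations this divergence is $E_2$.

Under a slightly stronger hypothesis on $I_P$, the growth condition can be dropped and the radius can be lowered.

\begin{theorem}\label{gap}
Let $f\in\OK\pq$ be transcendental over $K(q)$, and let it satisfy an equation $P=0$ over $K(q)$ with $\cL_P\ne0$. Suppose that, for infinitely many $\pp$, the reduction of $I_P$ modulo $\pp$ has no root in the prime field. Then there is $R_0<1$ such that $(q,f)$ does not have radius at least $R$ for any $R>R_0$.
\end{theorem}

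\begin{ex}
For any $F\in\ZZ[q,Y_0,\dots,Y_n]$, the equation $f=qF(q,f,\theta f,\dots,\theta^nf)$ has a unique formal solution. This solution lies in $\ZZ\pq$, and $I_P=1$. By Theorem \ref{gap}, it extends meromorphically to the unit disk only if it is algebraic. Euler's series $\sum_{m\ge1} m!\,q^m$ is a solution of this kind, so some convergence hypothesis is needed. The series $\sum q^m/(m-\sqrt2)$ shows that integrality is needed as well.
\end{ex}

\subsubsection{Proof method}

Let $n=\trdeg_KL$, and suppose that the $p$-curvature is not nilpotent at some prime of good reduction. Since $\theta^p=\theta$ in characteristic $p$, the reduced curve lies in the zero locus of the vector field $v^p-v$. The non-nilpotent part of the $p$-curvature gives directions in which this locus is hyperbolic. We construct the corresponding $p$-adic center manifold. It has dimension less than $n$, it contains the curve, and its equations modulo $p^\ell$ have degree $O(\ell)$. The pigeonhole principle then gives a polynomial of degree $d$ and height $e^{O(d)}$ whose restriction to the curve is divisible by $p^\ell$, with $\ell\ge d^{1+1/n}$. Jensen's formula and a zero lemma allow only $\ell\le d^{1+o(1)}$.

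Several ideas are borrowed. The overconvergence of the decomposition of a $p$-adic differential equation by radii of convergence goes back to Dwork and Robba \cite{DR}. Bézivin and Robba \cite{BR} combined such a phenomenon with the Borel--Dwork criterion for linear equations, and Theorem \ref{gap} is in their spirit. Overconvergence was used as a source of Diophantine gain by Calegari \cite{Cal}. The passage from nilpotence to rational exponents is Katz's. Our zero lemma is much less precise than those of Nesterenko \cite{Nes} and Binyamini \cite{Bin}, but it needs neither the $D$-property nor a regular vector field. In the converse direction to Corollary \ref{corscalar}, Krattenthaler and Rivoal \cite{KR} bound the denominators of a solution when an indicial polynomial splits over $\QQ$.

\subsection{Further directions and open problems}

These results do not settle Fonseca's question. They exclude every vector field with an irrational eigenvalue at the base point, and more generally every curve along which the $p$-curvatures are not almost all nilpotent. They do not show that the remaining curves are modular. We also do not know whether the exponents in Theorem \ref{main} are always integers, or whether the theorem holds for every positive radius, as it does for linear equations. The last problem is a counterpart, at singular points, of the integrality conjecture of Lam and Litt \cite{LL}.

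\subsection{Organization of this article}

Section \ref{secmod} collects the facts we need on $p$-curvature. Section \ref{seczero} proves the zero lemma. Section \ref{secman} constructs the invariant manifold and is independent of Section \ref{seczero}. Section \ref{secproof} combines these with Jensen's formula.

\subsection{Terminology and notation}

Let $k$ be a field and $\cD=k\lsq[\theta]$. A non-zero $\cL\in\cD$ can be written uniquely as $\sum_{j\ge e}q^jI_j(\theta)$, with $I_j\in k[X]$ and $I_e\ne0$. Its \emph{indicial polynomial} is $I_\cL=I_e$. If $e'$ is the corresponding index for $\cL'$, then
\begin{equation}\label{indmult}
I_{\cL\cL'}(X)=I_\cL(X+e')\,I_{\cL'}(X).
\end{equation}
In characteristic zero, every differential module over $k\lsq$ is isomorphic to some $\cD/\cD\cL$. It is \emph{regular singular with rational exponents} if the degree of $I_\cL$ is the order of $\cL$ and all the roots of $I_\cL$ are rational. Equivalently, it has a $\nabla$-stable lattice $\Lambda$, and for one (or any) such lattice the eigenvalues of $\nabla$ on $\Lambda/q\Lambda$ are rational.

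The order of vanishing at $q=0$ is denoted by $\ord$.

\section{Differential modules in characteristic $p$}\label{secmod}

Let $k$ be a finite field of characteristic $p$, and let $F\subset k\lsq$ be a subfield stable under $\theta$. Since $\theta^p=\theta$, the \emph{$p$-curvature}
\[
\Psi=\nabla^p-\nabla
\]
of a differential module $(V,\nabla)$ over $F$ is $F$-linear. It commutes with $\nabla$. It is compatible with extension of scalars, submodules and quotients. On the dual it is $-\Psi^{t}$, and on a tensor product it is $\Psi\otimes1+1\otimes\Psi$.

The Fitting decomposition $V=V^{\rm inv}\oplus V^{\rm nil}$, with $\Psi$ invertible on the first summand and nilpotent on the second, is a decomposition of differential modules. We set
\[
h(V)=\dim V^{\rm inv}.
\]
This number is additive in exact sequences.

\begin{lemma}\label{roots}
Let $V=\cD/\cD\cL$ over $k\lsq$. Then $I_\cL$ has at least $\dim V^{\rm nil}$ roots in $\FF_p$, counted with multiplicity.
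\end{lemma}

\begin{proof}
On $\ker\Psi$ we have $\prod_{i\in\FF_p}(\nabla-i)=0$. So, if $V^{\rm nil}\ne0$, it contains a vector $u\neq0$ with $\nabla u=iu$, and $q^{-i}u$ is horizontal. By induction, $V^{\rm nil}$ is a successive extension of trivial modules of rank one. Each of them contributes a factor $\theta-\theta g/g$ to a factorization of $\cL$. This factor has indicial polynomial $X-\ord g$, and we conclude by \eqref{indmult}.
\end{proof}

Now let $K$ be a number field. The union $\mathcal F$ of the rings $\OK[1/a]\lsq$, for integers $a\ge1$, is a $\theta$-stable subfield of $K\lsq$. It contains the field $L$ of Theorem \ref{main}, so $\cV_L$ is defined over $\mathcal F$. A differential module over $\mathcal F$, or a morphism between two of them, can be reduced modulo almost every $\pp$.

\begin{coro}[cf.\ \cite{Kat}]\label{katz}
A differential module over $\mathcal F$ whose $p$-curvature is nilpotent modulo almost all $\pp$ is regular singular with rational exponents.
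\end{coro}

\begin{proof}
Choose a cyclic vector over $\mathcal F$, annihilated by an operator $\cL$ of order $n$ equal to the rank. For almost all $\pp$, the indicial polynomial of $\cL\bmod\pp$ is $I_\cL\bmod\pp$. By Lemma \ref{roots}, $I_\cL$ has degree $n$, and each of its roots $\lambda$ satisfies $\lambda^p\equiv\lambda$ modulo almost every prime of a splitting field. By the Chebotarev theorem, $\lambda\in\QQ$.
\end{proof}

\section{A polynomial zero lemma}\label{seczero}

In this section $K$ is any field of characteristic zero.

\begin{prop}\label{zero}
Let $\varphi\in K\pq^N$ and $\Delta\in K[X_1,\dots,X_N]$ be such that $\Delta(\varphi)\ne0$. Suppose that $\theta\varphi=v(\varphi)$ for some $v\in K[X,1/\Delta]^N$. Then there is a constant $C$ such that
\[
\ord P(\varphi)\le d^{\,C}
\]
for all $d\ge2$ and all $P\in K[X]$ of degree at most $d$ with $P(\varphi)\neq0$.
\end{prop}

\begin{proof}
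Otherwise there are integers $d_j\ge2$ and polynomials $P_j$ of degree at most $d_j$ with $d_j^{\,j}<\ord P_j(\varphi)<\infty$. Fix a non-principal ultrafilter on the indices $j$. The objects constructed below depend on $j$, which we omit, and assertions about them are meant for a set of indices in the ultrafilter. A quantity is \emph{small} if it is at most $d_j^{\,C}$ for some constant $C$, and \emph{large} otherwise. The value $\infty$ is large, and a large quantity tends to infinity along the ultrafilter. We also regard $v$ as the derivation $\sum v_i\partial_i$.

\smallskip
\emph{Step 1: a nearby curve.}
Renumber the variables so that $X_1,\dots,X_e$ is a maximal family with the following property: every non-zero polynomial of small degree in these variables has small order along $\varphi$. In particular, $\varphi_1,\dots,\varphi_e$ are algebraically independent over $K$.

For $i>e$ there is a non-zero $G_i\in K[X_1,\dots,X_e,X_i]$ of small degree with $\ord G_i(\varphi)$ large. Passing to a factor, we may assume that $G_i$ is irreducible. It involves $X_i$. The resultant of $G_i$ and $\partial_iG_i$ with respect to $X_i$ is a non-zero polynomial of small degree in $X_1,\dots,X_e$, and it lies in the ideal $(G_i,\partial_iG_i)$. Hence $\ord\partial_iG_i(\varphi)$ is small. By Hensel's lemma there is $\tilde\varphi\in K\pq^N$ such that
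\[
\tilde\varphi_i=\varphi_i\ \ (i\le e),\qquad G_i(\tilde\varphi)=0\ \ (i>e),
\]
and such that the order $\mu$ of $\eta=\varphi-\tilde\varphi$ is large. We claim that
\begin{equation}\label{liouv}
\text{if $\deg H$ is small and $\ord H(\varphi)$ is large, then }H(\tilde\varphi)=0 .
\end{equation}
Let $b\in K[X_1,\dots,X_e]$ be the product of the leading coefficients of the $G_i$. The algebra $K[X,1/b]/(G_{e+1},\dots,G_N)$ is free of small rank over $K[X_1,\dots,X_e,1/b]$. Clearing denominators in the characteristic polynomial of $H$, we obtain a non-zero $R\in K[X_1,\dots,X_e,Y]$ of small degree with $R(\varphi_1,\dots,\varphi_e,H(\tilde\varphi))=0$. If $H(\tilde\varphi)\ne0$, we may divide $R$ by a power of $Y$ and assume that $R(X_1,\dots,X_e,0)\neq0$. Then
\[
\ord H(\tilde\varphi)\le\ord R(\varphi_1,\dots,\varphi_e,0)
\]
is small. But $\ord H(\tilde\varphi)\ge\min(\mu,\ord H(\varphi))$ is large. This proves \eqref{liouv}.

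Applying \eqref{liouv} to $P_j$ shows that $\eta\ne0$. The series $(vG_i)(\varphi)=\theta(G_i(\varphi))$ has large order, so applying \eqref{liouv} to the numerator of $vG_i$ shows that $(vG_i)(\tilde\varphi)=0$.

\smallskip
\emph{Step 2: an almost invariant subspace.}
Set $V=K\lsq^N$ and $\Lambda=K\pq^N$, and endow $V$ with the connection $\nabla\xi=\theta\xi-Dv(\varphi)\xi$, which does not depend on $j$. Let $T\subset V$ be the common kernel of the linear forms $dG_i(\tilde\varphi)$, $i>e$. It has dimension $e$. Write $\ord_Tu$ for the largest $a$ such that $u\in T+q^a\Lambda$. The number $s=\max_{i>e}\ord\partial_iG_i(\tilde\varphi)$ is small, and the shape of the $G_i$ gives
\begin{equation}\label{ordT}
\ord_Tu\le\min_{i>e}\ord\big(dG_i(\tilde\varphi)u\big)\le\ord_Tu+s .
\end{equation}
The first $e$ coordinates of $\eta$ vanish, so $M=\ord_T\eta$ satisfies $\mu\le M\le\mu+s$.

Both $\theta\tilde\varphi$ and $v(\tilde\varphi)$ belong to $T$. Since $\theta\eta=v(\varphi)-\theta\tilde\varphi$, Taylor's formula gives
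\begin{equation}\label{etahor}
\ord_T\nabla\eta\ge2\mu-O(1).
\end{equation}

The derivations $\partial/\partial\varphi_l$, $l\le e$, extend to the field $K(\tilde\varphi)$, and the vectors $\partial\tilde\varphi/\partial\varphi_l$ span $T$. Applying these derivations to $(vG_i)(\tilde\varphi)=0$ shows that $d(vG_i)(\tilde\varphi)$ vanishes on $T$. Now let $\xi\in T\cap\Lambda$. In the identity
\[
dG_i(\varphi)\nabla\xi=\theta\big(dG_i(\varphi)\xi\big)-d(vG_i)(\varphi)\xi ,
\]
both terms on the right have order at least $\mu-O(1)$. By \eqref{ordT},
\begin{equation}\label{Tinv}
\ord_T\nabla\xi\ge\mu-s-O(1)\qquad(\xi\in T\cap\Lambda).
\end{equation}

\smallskip
\emph{Step 3: passage to the limit.}
Let $\xi_1,\dots,\xi_e$ be a basis of $T\cap\Lambda$. Write $\eta=q^M\xi_0+\tau$ with $\xi_0\in\Lambda$ and $\tau\in T\cap q^\mu\Lambda$. Then $\xi_0,\dots,\xi_e$ is part of a basis of $\Lambda$. By \eqref{etahor} and \eqref{Tinv}, the vectors
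\[
(\nabla+M)\xi_0,\quad\nabla\xi_1,\quad\dots,\quad\nabla\xi_e
\]
are linear combinations of $\xi_1,\dots,\xi_e$, up to errors of large order. The coefficients have poles of bounded order.

Let $K^*$ be the ultrapower of $K$, and pass to the ultraproduct in each coefficient of these series. The errors disappear, and the $\xi_l$ remain independent modulo $q$. So $V\otimes K^*\lsq$ has a subquotient of rank one, generated by a vector killed by $\nabla+M^*$, where $M^*\in K^*$ is the class of $M$.

Write $V=\cD/\cD\cL$ over $K\lsq$. Over $K^*\lsq$, the subquotient gives a factor $\theta+M^*-\theta g/g$ of $\cL$. By \eqref{indmult}, the non-zero polynomial $I_\cL\in K[X]$ has a root in $-M^*+\ZZ$. But the integer $M$ tends to infinity, so $M^*$ is transcendental over $K$. This is a contradiction.
\end{proof}

\section{Overconvergent invariant manifolds}\label{secman}

\subsection{Notation and statement}

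Let $\mathcal O$ be the ring of integers of a finite unramified extension of $\QQ_p$, with residue field $k$. The $p$-adic completion $\cE$ of $\mathcal O\pq[1/q]$ is a complete discrete valuation ring with uniformizer $p$ and residue field $k\lsq$. The derivation $\theta$ extends continuously to $\cE$.

Let $\varphi\in\mathcal O\pq^N$ and $\Delta\in\mathcal O[X_1,\dots,X_N]$ satisfy $\Delta(\varphi)\not\equiv0\pmod p$. Set $A=\mathcal O[X,1/\Delta]$, so that evaluation at $\varphi$ defines a homomorphism $\varphi^*:A\to\cE$. Let $v=\sum v_i\partial_i$ be a derivation of $A$ such that $\theta\varphi_i=v_i(\varphi)$ for all $i$. Consider the differential module
\[
\cT=\bigoplus_{i=1}^Nk\lsq\,dX_i,\qquad\nabla dX_i=\sum_l(\partial_lv_i)(\varphi)\,dX_l ,
\]
and set $h=h(\cT)$.

\begin{theorem}\label{thin}
Suppose that $h\ge1$. There is a constant $C$ with the following properties.
\begin{enumerate}
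\item For all $d,\ell\ge1$, the classes $P(\varphi)\bmod p^\ell$, with $P\in\mathcal O[X]$ of degree at most $d$, lie in an $\mathcal O$-submodule of $\cE/p^\ell\cE$ generated by at most $C(d+\ell)^{N-h}$ elements.
\item Suppose moreover that $h\ge N-1$ and $\varphi_1=q$. If $P\in\mathcal O[X]$ has degree at most $d$, with $d\ge1$, and $P(\varphi)$ has valuation $w<\infty$ in $\cE$, then $\ord P(\varphi)\le C(d+w)$.
\end{enumerate}
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{Adapted coordinates}

Let $\fP$ be the kernel of $A\to k\lsq$. It is a prime ideal which contains $p$ and is stable under $v$. Set $\bar A=A/\fP$. Let $\kappa\subset k\lsq$ be its fraction field, and let $m=\trdeg_k\kappa$. The local ring $A_\fP$ is regular of dimension $N-m+1$, and $p$ is one of a regular system of parameters.

The derivation $v$ makes $\mathcal N=(\fP/\fP^2)\otimes_{\bar A}\kappa$ a differential module over $\kappa$. As $k$ is perfect, we have an exact sequence of differential modules
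\[
0\to\kappa\cdot p\to\mathcal N\xrightarrow{\ d\ }\bigoplus_i\kappa\,dX_i\to\Omega^1_{\kappa/k}\to0 .
\]
The $p$-curvature vanishes on $\kappa\cdot p$. It also vanishes on $\Omega^1_{\kappa/k}$, because $\Psi(dg)=d(\theta^pg-\theta g)=0$. Therefore $h(\mathcal N)=h$, and $p\in\mathcal N^{\rm nil}$.

Set $c=N-m-h\ge0$. Choose column vectors $y=(y_1,\dots,y_h)$ and $z=(z_0,\dots,z_c)$ of elements of $\fP$ which lift bases of $\mathcal N^{\rm inv}$ and $\mathcal N^{\rm nil}$ respectively, with $z_0=p$. We may multiply $\Delta$ by any polynomial outside $\fP$. Doing so, we may assume that $\fP=(y,z)$ and that
\begin{equation}\label{normal}
v(y)=\Lambda_0y+Q(y,z),\qquad v(z)=\Gamma z+Q'(y,z),
\end{equation}
where $\Lambda_0$ and $\Gamma$ are matrices over $A$, and $Q,Q'$ are vectors of quadratic forms over $A$.

The connection $v-\Lambda_0$ on $\bar A^h$ is, over $\kappa$, dual to $\mathcal N^{\rm inv}$. So its $p$-curvature matrix $U$ is invertible over $\kappa$. Enlarging $\Delta$ once more, we may assume that $U$ is invertible over $\bar A$.

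Write $A=\mathcal O[X_0,\dots,X_N]/(X_0\Delta-1)$, and let $A_{\le d}$ be the image of the polynomials of degree at most $d$. Consider the polynomial ring
\[
S=A[Y_1,\dots,Y_h,Z_0,\dots,Z_c]=\bigoplus_{j\ge0}S_j ,
\]
graded by the degree in $Y$ and $Z$. Let $S_j(d)$ be the set of forms of degree $j$ with coefficients in $A_{\le d}$. Let $\ev:S\to\cE$ be the homomorphism which extends $\varphi^*$ and sends $Y,Z$ to $\varphi^*y,\varphi^*z$. Then
\[
\ev(S_j)\subset p^j\cE .
\]

Define two derivations of $S$. The derivation $v_0$ extends $v$, with $v_0Y=\Lambda_0Y$ and $v_0Z=\Gamma Z$. The derivation $v_1$ is $A$-linear, with $v_1Y=Q(Y,Z)$ and $v_1Z=Q'(Y,Z)$. Thus $v_0$ preserves the grading and $v_1$ raises it by one. By \eqref{normal},
\begin{equation}\label{intertw}
\theta\circ\ev=\ev\circ(v_0+v_1).
\end{equation}

\subsection{Two lemmas}

\begin{lemma}[Division]\label{division}
There are a constant $C$ and a set $\mathcal B$ of monomials in $X_0,\dots,X_N$ with the following properties. The set $\mathcal B$ is a $k$-basis of $\bar A$, and it has at most $C(d+1)^m$ elements of degree at most $d$. Every $a\in A_{\le d}$ can be written as
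\[
a=b+\sum_ia_iy_i+\sum_ia_i'z_i,\qquad a_i,a_i'\in A_{\le d+C},
\]
where $b$ is an $\mathcal O$-linear combination of elements of $\mathcal B$ of degree at most $d$. If $a\in\fP$, we can take $b=0$.
\end{lemma}

\begin{proof}
Take a Gröbner basis of the kernel of $k[X_0,\dots,X_N]\to\bar A$, for a monomial order which refines the degree, and let $\mathcal B$ be the set of standard monomials. Lift the basis to polynomials $g_i$ over $\mathcal O$ of the same degrees. Division modulo $p$ gives $a=b+\sum b_ig_i+pb'$, with $b,b_i,b'$ of degree at most $d$, and with $b=0$ if $a\in\fP$. Finally, each $g_i$ is a fixed $A$-linear combination of $y$ and $z$.
\end{proof}

In particular, to every $E\in S_j(d)$ whose coefficients lie in $\fP$ we can associate an element
\begin{equation}\label{rho}
\rho(E)\in S_{j+1}(d+C)\quad\text{with}\quad\ev\rho(E)=\ev E .
\end{equation}

Consider the operator $\cH=v_0-\Lambda_0$ on $S^h$. It preserves the grading and the submodule $A[Z]^h$.

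\begin{lemma}[Homological equation]\label{homol}
There is an operator $\mathcal G$ on $A[Z]^h$ such that $\cH\mathcal GE\equiv E\pmod\fP$ for every $E$. It preserves the degree $j$ in $Z$, and it raises the degree of the coefficients by at most a constant independent of $j$.
\end{lemma}

\begin{proof}
Modulo $\fP$, the operator $\cH$ is the tensor product of the connections $v_0$ on $\bar A[Z]$ and $v-\Lambda_0$ on $\bar A^h$. Hence
\[
\cH^p-\cH=\Psi_Z+U\quad\text{on }\bar A[Z]^h ,
\]
where $\Psi_Z=v_0^p-v_0$ is an $\bar A$-linear derivation of $\bar A[Z]$, applied to each component. It commutes with $U$. On linear forms it is the $p$-curvature of $\mathcal N^{\rm nil}$.

Let $t\ge c+1$ be a power of $p$. Then $\Psi_Z^t$ is a derivation which kills $\bar A$ and all the $Z_i$, so it is zero. Therefore $(\cH^p-\cH)^t=U^t$ modulo $\fP$. Lift $U^{-t}$ to a matrix $U'$ over $A$, and set
\[
\mathcal G=(\cH^{p-1}-1)(\cH^p-\cH)^{t-1}U' .
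\]
This is a fixed polynomial in $\cH$ composed with a fixed matrix, which gives the bound on degrees.
\end{proof}

\subsection{The invariant manifold}

\begin{prop}\label{manifold}
There are a constant $C_1$ and vectors $F_j\in S_j(C_1(j-1))^h$, for $j\ge2$, such that
\begin{equation}\label{graph}
\varphi^*y+\sum_{j\ge2}\ev F_j=0\quad\text{in }\cE^h .
\end{equation}
\end{prop}

\begin{proof}
Set $F_1=Y$ and $R_2=0$. For $j\ge2$ we define $E_j,F_j\in S_j^h$, a matrix $\Lambda_{j-1}$ over $S_{j-1}$, and $R_{j+1}\in S_{j+1}^h$ by induction. First put
\[
E_j=v_1F_{j-1}+R_j-\sum_{i=1}^{j-2}\Lambda_iF_{j-i}.
\]
By sorting its monomials, write $E_j=E_j^0+\Lambda_{j-1}Y$ with $E_j^0\in A[Z]^h$. Then put
\[
F_j=-\mathcal GE_j^0,\qquad R_{j+1}=\rho(\cH F_j+E_j^0).
\]
The last expression is defined by Lemma \ref{homol} and \eqref{rho}.

Let us bound the degrees. Let $C_0$ bound the amount by which each of $v_1$, $\cH$, $\mathcal G$ and $\rho$ raises the degree of the coefficients. We claim that the coefficients of $E_j$ have degree at most $e_j=3C_0(2j-3)$. This is clear for $j=2$. If it holds for $E_i$, then the coefficients of $\Lambda_{i-1}$, $F_i$ and $R_{i+1}$ have degrees at most $e_i$, $e_i+C_0$ and $e_i+3C_0$ respectively. The claim follows from the inequalities
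\[
e_{j-1}+3C_0\le e_j,\qquad e_{i+1}+e_{j-i}+C_0=3C_0(2j-4)+C_0\le e_j .
\]
We can therefore take $C_1=6C_0$.

Now consider the formal sums $F=\sum_{j\ge1}F_j$ and $\Lambda=\sum_{i\ge0}\Lambda_i$. The component of degree one of $(v_0+v_1)F-\Lambda F$ is $\cH Y=0$. For $j\ge2$, the component of degree $j$ is
\[
\cH F_j+E_j-R_j-\Lambda_{j-1}Y=(\cH F_j+E_j^0)-R_j .
\]
Its image under $\ev$ is $\ev R_{j+1}-\ev R_j$. Since $\ev S_j\subset p^j\cE$, all the series converge in $\cE$, and the sum of these images telescopes to zero. By \eqref{intertw}, the vector $u=\ev F$ satisfies
\[
\theta u=(\ev\Lambda)u,\qquad\ev\Lambda\equiv\varphi^*\Lambda_0\pmod p .
\]
Suppose that $u\ne0$. Dividing $u$ by a power of $p$ and reducing modulo $p$, we obtain a non-zero vector of $k\lsq^h$ killed by $\theta-\varphi^*\Lambda_0$. It is then killed by the $p$-curvature $U$, which is invertible. So $u=0$, and this is \eqref{graph}.
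\end{proof}

\subsection{Proof of Theorem \ref{thin}}

Let $C_2$ be an integer which exceeds $C_1$ and the constant of Lemma \ref{division}. Fix $d$ and $\ell$. Let $W\subset\cE/p^\ell\cE$ be the $\mathcal O$-module generated by the elements
\[
\varphi^*(b\,z_1^{a_1}\cdots z_c^{a_c}),\qquad b\in\mathcal B,\quad\deg b\le d+C_2\ell,\quad a_1+\dots+a_c<\ell .
\]
As $m+c=N-h$, their number is $O((d+\ell)^{N-h})$.

We show by descending induction on $j$ that $\ev S_j(d+C_2j)$ lies in $W$ modulo $p^\ell$. This is trivial for $j\ge\ell$. Let $j<\ell$, and consider a monomial $aY^\alpha Z^\beta\in S_j(d+C_2j)$.

If $\alpha\neq0$, use \eqref{graph} to replace one factor $Y_i$. The term coming from $F_l$, where $l\geq 2$, belongs to $S_{j+l-1}(d+C_2(j+l-1))$, so the induction hypothesis applies to it.

If $\alpha=0$, apply Lemma \ref{division} to $a$. The image of $bZ^\beta$ is in $W$, because $z_0=p\in\mathcal O$. The remaining terms come from $S_{j+1}(d+C_2(j+1))$.

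The case $j=0$ proves (1).

For (2), we have $m\ge1$ because $q\in\kappa$, while $m+c=N-h\le1$. So $m=1$ and $c=0$. Apply the above with $\ell=w+1$. Modulo $p^{w+1}$, the series $P(\varphi)$ is an $\mathcal O$-linear combination of the $\varphi^*b$, with $b\in\mathcal B$ of degree at most $d+C_2(w+1)$. The $\varphi^*b$ are linearly independent modulo $p$, so all the coefficients are divisible by $p^w$. Hence the reduction $g$ of $p^{-w}P(\varphi)$ is a non-zero element of $\bar A$ of degree $O(d+w)$.

The field $\kappa$ is a function field in one variable over $k$, and $\ord$ is one of its places. The divisor of poles of $g$ has degree $O(d+w)$, and therefore so does its divisor of zeros. We conclude that $\ord P(\varphi)\le\ord g=O(d+w)$. \qed

\section{Proof of the main results}\label{secproof}

\subsection{An ambient vector field}\label{ambient}

Let $\mathbf f\in\OK\pq^s$ generate a $\theta$-stable field $L$ of transcendence degree $n\ge1$ over $K$. Choose a transcendence basis $\varphi_1,\dots,\varphi_n$ among the $f_i$. Choose a $\ZZ$-linear combination $\varphi_{n+1}$ of the $f_i$ such that $L=K(\varphi)$, where $\varphi=(\varphi_1,\dots,\varphi_{n+1})$. Let $G\in\OK[X_1,\dots,X_{n+1}]$ be a polynomial, irreducible over $K$, with $G(\varphi)=0$. Then $\partial_{n+1}G(\varphi)\ne0$.

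There is a multiple $\Delta$ of $\partial_{n+1}G$ in $\OK[X]$ such that $\Delta(\varphi)\neq0$ and $\theta\varphi_i=v_i(\varphi)$ for $i\le n$, with $v_i\in\OK[X,1/\Delta]$. For any scalar $\lambda$, set
\[
v_{n+1}=\frac{\lambda G-\sum_{i\le n}v_i\partial_iG}{\partial_{n+1}G},\qquad v=\sum_{i=1}^{n+1}v_i\partial_i .
\]
Then $vG=\lambda G$. Differentiating $G(\varphi)=0$ shows that $\theta\varphi=v(\varphi)$. Taking $\lambda=0$, we see that Proposition \ref{zero} applies to $\varphi$.

Call a prime $\pp$ of $K$ \emph{good} if it is unramified over $\QQ$ and $\Delta(\varphi)\not\equiv0\pmod\pp$. Almost all primes are good. For a good $\pp$, let $\cV_\pp$ be the reduction of $\cV_L$ in the basis $d\varphi_1,\dots,d\varphi_n$. Let $\mathcal O$ be the ring of integers of the unramified quadratic extension of $K_\pp$, and choose $\lambda\in\mathcal O$ whose reduction is not in $\FF_p$.

We are now in the setting of Section \ref{secman}, with $N=n+1$. The non-zero element $dG(\varphi)$ of $\cT$ satisfies $\nabla dG(\varphi)=\lambda\,dG(\varphi)$. It spans a submodule with $p$-curvature $\lambda^p-\lambda\neq0$, and the quotient is $\cV_\pp$ after extension of scalars. Hence
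\begin{equation}\label{codim}
N-h(\cT)=n-h(\cV_\pp).
\end{equation}

\subsection{The basic inequality}

\begin{lemma}\label{basic}
In the situation of Paragraph \ref{ambient}, let $\pp\mid p$ be a good prime with $h(\cV_\pp)\ge1$. Suppose that $\mathbf f$ has radius at least $R$. Put
\[
T(r)=\sum_\sigma\sum_{i\le n}T(r,\varphi_i^\sigma\circ\chi_\sigma).
\]
Then there is a constant $C$ with the following property. For every $d\ge2$ there is a non-zero $P\in\ZZ[X_1,\dots,X_n]$ of degree at most $d$ such that the order $M$ of $P(\varphi)$ and its valuation $w$ in $\cE$ satisfy $w\ge d^{1+1/n}$ and
\begin{equation}\label{ineq}
w\log p\le Cd+d\,T(r)+M\log\frac1{r^{[K:\QQ]}R}\qquad(0<r<1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\lceil d^{1+1/n}\rceil$. By Theorem \ref{thin}(1) and \eqref{codim}, the number of classes $P(\varphi)\bmod p^\ell$ with $\deg P\le d$ is at most
\[
\exp\big(O(\ell(d+\ell)^{n-1})\big)=\exp\big(O(d^{n+1})\big).
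\]
There are at least $d^n/n!$ monomials of degree at most $d$ in $X_1,\dots,X_n$. By the pigeonhole principle, there is a non-zero $P\in\ZZ[X_1,\dots,X_n]$ of degree at most $d$ with
\[
P(\varphi)\in p^\ell\cE,\qquad\log\|P\|_1=O(d),
\]
where $\|P\|_1$ is the sum of the absolute values of the coefficients. Since $\varphi_1,\dots,\varphi_n$ are algebraically independent, we have $P(\varphi)=aq^M+\cdots$ with $a\in\OK$ non-zero. Moreover $a\in\pp^w$ and $w\ge\ell$. Hence
\[
w\log p\le\sum_\sigma\log|\sigma(a)|.
\]

The function $P(\varphi^\sigma\circ\chi_\sigma)$ is meromorphic on $D$, with leading term $\sigma(a)\chi_\sigma'(0)^Mz^M$. Jensen's formula gives
\[
\log|\sigma(a)|+M\log\big(r|\chi_\sigma'(0)|\big)\le T\big(r,P(\varphi^\sigma\circ\chi_\sigma)\big)\le\log\|P\|_1+d\sum_{i\le n}T(r,\varphi_i^\sigma\circ\chi_\sigma).
\]
Summing over $\sigma$ gives \eqref{ineq}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

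We may assume that $n\ge1$. Suppose that $h(\cV_\pp)\ge1$ for some good $\pp$, and apply Lemma \ref{basic} with $R=1$. By Proposition \ref{zero}, we have $M\le d^{\,C'}$ for some constant $C'\ge1$. Take $r=1-d^{-C'}$. Then $M\log(1/r)=O(1)$. Since the functions have order zero, $T(r)=O(d^{\,\varepsilon})$ for every $\varepsilon>0$. So \eqref{ineq} gives
\[
d^{1+1/n}\log p=O(d^{1+\varepsilon}),
\]
which is false for $\varepsilon<1/n$ and $d$ large.

Thus the $p$-curvature is nilpotent at every good prime. The last assertion of the theorem follows from Corollary \ref{katz}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{corF}]
Embed $\mathcal X$ in a projective space over $\OK$, and let $e$ be the class number of $K$. The $\OK$-module $\hat\varphi(0)^*\mathcal O(e)$ is free and is generated by the forms of degree $e$. So a single form $s_0$ generates it, and then $s_0$ also generates $\hat\varphi^*\mathcal O(e)$. The series $\hat\varphi^*(s/s_0)$, where $s$ runs over the monomials of degree $e$, form a tuple $\mathbf f$ of elements of $\OK\pq$.

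By Zariski-density, $\hat\varphi^*$ identifies $K(X)$ with $L=K(\mathbf f)$, and $v$ with $\theta$. Take $\chi_\sigma(z)=R_\sigma z$. By \cite[Theorem 4.11]{Fon}, the restriction of a rational function to a Zariski-dense curve of moderate growth has characteristic $O(1+\log\frac1{1-r})$. Hence $\mathbf f$ is arithmetic, and Theorem \ref{main} applies.

The vector field $v$ vanishes at $\hat\varphi(0)$, since $\theta\hat\varphi$ vanishes at $q=0$. The lattice $\hat\varphi^*\Omega^1_{X/K}\subset\cV_L$ is stable under $\nabla$. Modulo $q$, the operator $\nabla$ acts on it by the transpose of the linear part of $v$. The eigenvalues of this linear part are therefore rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corscalar}]
As $f$ satisfies a non-trivial differential equation over $L_0$, the field $L=L_0(f,\theta f,\dots)$ is generated over $L_0$ by finitely many derivatives of $f$. Adjoining them keeps the tuple arithmetic. Indeed, $\chi_\sigma=q\circ\chi_\sigma$ is meromorphic of order zero, and
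\[
(\theta g)^\sigma\circ\chi_\sigma=\frac{\chi_\sigma}{\chi_\sigma'}\,(g^\sigma\circ\chi_\sigma)' .
\]
The module $\cV'=\Omega^1_{L/L_0}\otimes_LK\lsq$ is a quotient of $\cV_L$, so by Theorem \ref{main} it is regular singular with rational exponents. It has rank $t=\trdeg_{L_0}L$, and it is generated over $\cD$ by $df$. Thus $\cV'=\cD/\cD\cL_0$, where $I_{\cL_0}$ has $t$ rational roots.

Differentiating the equation $P=0$ gives $\cL_P(\nabla)\,df=0$, so that $\cL_P\in\cD\cL_0$. By \eqref{indmult}, $I_{\cL_0}$ divides $I_P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cordiv}]
Let $L=\QQ(q,f_1,\dots,f_n)$ and $E=\sum e_mq^m$. In the basis $df_1\wedge\dots\wedge df_n$, the connection on the determinant of $\Omega^1_{L/\QQ(q)}\otimes_L\QQ\lsq$ is $\theta+E$. By Theorem \ref{main}, its $p$-curvature is zero for almost all $p$. By Jacobson's formula, this $p$-curvature is $E^p+\theta^{p-1}E-E$. Modulo $p$, the coefficient of $q^{mp}$ in this series is $e_m-e_{mp}$.
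\end{proof}

\subsection{Proof of Theorem \ref{gap}}

Let $L=K(q,f,\theta f,\dots)$. Apply Paragraph \ref{ambient} to a generating tuple $(q,f,\dots,\theta^sf)$, with $\varphi_1=q$. Here $n\ge2$, since $f$ is transcendental over $K(q)$.

As in the proof of Corollary \ref{corscalar}, the module $\cV_L$ has a quotient $\cD/\cD\cL_0$ of rank $n-1$, defined over $\mathcal F$, such that $I_{\cL_0}$ divides $I_P$. By the hypothesis on $I_P$ and Lemma \ref{roots}, there is a good prime $\pp$ at which this quotient has invertible $p$-curvature. Thus $h(\cV_\pp)\ge n-1\geq 1$. By \eqref{codim}, Theorem \ref{thin}(2) applies. Let $C'$ be its constant.

Suppose that $(q,f)$ has radius at least $R$. Then so does the generating tuple, and Lemma \ref{basic} applies, with $M\le C'(d+w)$. Fix $r$, divide \eqref{ineq} by $w$, and let $d$ tend to infinity. Since $d=o(w)$, we obtain
\[
\log p\le C'\log^+\frac1{r^{[K:\QQ]}R}.
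\]
Letting $r$ tend to $1$ gives $R\le p^{-1/C'}$. We can therefore take $R_0=p^{-1/C'}$. \qed

\end{document}
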